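\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\theoremstyle{remark}
\newtheorem{const}[proposition]{Construction}
\newtheorem*{convention}{Conventions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}

\begin{document}
\title{Almost-concordance and dual spheres}
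\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the almost-concordance conjecture: in a closed oriented $3$--manifold other than $S^3$, a free homotopy class without a dual sphere contains infinitely many knots that are distinct modulo topological concordance and local knotting. The same holds for links. Moreover, with the crossing change metric, the set of almost-concordance classes in a homotopy class either is a point or contains a bi-Lipschitz copy of $\Z^r$ for every $r$. The two cases are distinguished by the mod $2$ homology of finite covers.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $Y$ is a closed, connected, oriented $3$--manifold other than $S^3$, and $\pi=\pi_1(Y)$. Links in $Y$ are smooth, nonempty, ordered and oriented. Two links are \emph{concordant} if they cobound disjoint locally flat annuli in $Y\times[0,1]$. \emph{Almost-concordance} is the equivalence relation generated by concordance and by tying local knots into components. Its smooth version describes concordance by piecewise linear annuli that need not be locally flat~\cite{Rol85}.

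Fix a tuple $x=(x_1,\dots,x_m)$ of free homotopy classes of loops in $Y$, and let $\AC(Y,x)$ be the set of almost-concordance classes of links in the class $x$. This set has a metric: $d(L,L')$ is the least number of crossing changes in a sequence of crossing changes and almost-concordances from $L$ to $L'$. We say that $x$ \emph{has dual spheres} if there are a link $L=K_1\cup\dots\cup K_m$ in $x$ and disjoint embedded spheres $S_1,\dots,S_m\subset Y$ such that $S_i$ meets $L$ transversely in a single point, which lies on $K_i$.

The almost-concordance conjecture, proposed by Celoria~\cite{Cel18} and put in its present form by Friedl, Nagel, Orson and Powell~\cite{FNOP19}, says that for $m=1$ the set $\AC(Y,x)$ is infinite unless $x$ has a dual sphere. It is the implication (\ref{it:finite})$\implies$(\ref{it:dual}) of our main theorem.

\begin{theorem}\label{thm:main}
For every $Y\neq S^3$ and every $x$, the following conditions are equivalent.
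\begin{enumerate}[(a)]
\item\label{it:dual} The class $x$ has dual spheres.
\item\label{it:one} Any two links in $x$ are smoothly concordant.
\item\label{it:finite} The set $\AC(Y,x)$ is finite.
\item\label{it:bounded} The metric space $\AC(Y,x)$ is bounded.
\item\label{it:cover} For a link $L$ in $x$ and every finite cover $\wt Y\to Y$, the components of the preimage of $L$ are linearly independent in $H_1(\wt Y;\F_2)$.
\end{enumerate}
\end{theorem}

The conjecture was proved for the trivial class in every $Y$ in~\cite{FNOP19}, along with some other cases; see also Yildiz~\cite{Yil18}, who used Schneiderman's self-linking invariant~\cite{Sch03}. Nagel, Orson, Park and Powell~\cite{NOPP19} proved it for all classes in lens spaces. The most recent progress known to us is due to Stees~\cite{Ste23,Ste25}, who extended Milnor's invariants to knots in $3$--manifolds and confirmed the conjecture for large families of classes in aspherical manifolds. The implication (\ref{it:dual})$\implies$(\ref{it:one}) is the concordance light bulb trick, which is known; compare~\cite{DNPR18,FNOP19,Yil18}.

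When there are no dual spheres we prove considerably more than the conjecture asks. Write $X_L$ for the exterior of $L$, write $N(L)$ for the kernel of $\pi_1(X_L)\to\pi$, and write $N(L)_q$ for the $q$-th term of its lower central series.

\begin{theorem}\label{thm:flats}
Suppose that $x$ does not have dual spheres. For every link $L$ in $x$ and every $r\geq 1$, there are links $L(k)$ in $x$, for $k\in\Z^r$, and a constant $C$, such that $L(0)=L$ and
\[ C^{-1}|k-k'|\leq d\big(L(k),L(k')\big)\leq C|k-k'|. \]
Furthermore there are maps $X_{L(k)}\to X_L$ over $\pi$ that restrict to meridian preserving homeomorphisms of the boundaries, and that induce isomorphisms on $\Z\pi$--homology and isomorphisms
\[ \pi_1(X_{L(k)})/N(L(k))_q\xrightarrow{\cong}\pi_1(X_L)/N(L)_q \quad\text{for all } q. \]
\end{theorem}

Thus the lower central series quotients on which Milnor-type invariants are based do not tell these links apart.

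Tying a local knot is the simplest satellite operation of winding number one. For many $Y$, including all hyperbolic manifolds~\cite{Ago13}, we can discard all such operations.

\begin{theorem}\label{thm:satellites}
Suppose in addition that some finite cover of $Y$ has first Betti number at least two. Then Theorem~\ref{thm:flats} holds with $d$ replaced by the pseudometric $d'$ in which winding number one satellite operations on components, and their inverses, also cost nothing.
\end{theorem}

\subsection{A value group for the collection of signatures}

Our approach has parallels with the treatment of triple linking numbers by Davis, Nagel, Orson and Powell~\cite{DNOP20}. They compare link exteriors through bordisms over $B\Z^n$ that are built from $2$--handles. The numbers they extract can each be completely indeterminate. However the ambiguities are correlated, so that the whole collection has a nontrivial value group, whose elements they realise using the Borromean rings.

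We work with a finite quotient $Q$ of $\pi_1(X_L)$ in which the meridians normally generate an abelian $p$--group $A$. The group $\Omega_3(BQ)$ is finite, so we use the twisted signatures of a bordism in place of the bordism class. There is one signature for each irreducible representation of $Q$, and these are in general changed by local knotting. Taken together they form a virtual character of $Q$, and a local knot only alters its values on $A$. Our value group is therefore the space of class functions on $Q$ modulo those supported on $A$. We call the resulting invariant the \emph{total signature}. To vary it, we attach $2$--handles along curves that are entangled with $L$ by Borromean braids.

The ingredients are classical. The invariant is the Atiyah--Singer invariant~\cite{AS68} of a branched cover. The use of prime power covers follows Casson and Gordon~\cite{CG86}. The construction of the links is a low-dimensional form of the realisation of Hermitian forms in homology surgery~\cite{CS74}.

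\subsection{Finite covers}

The total signature is useful only if $A\neq 1$, and such a quotient $Q$ exists when (\ref{it:cover}) fails. So the step that makes the method apply to every $Y$ and $x$ is to find dual spheres using only information about finite covers.

For free groups, the fact that finite quotients detect primitive elements is due to Puder and Parzanchevski~\cite{PP15}, with other proofs by Wilton~\cite{Wil18} and by Garrido and Jaikin-Zapirain~\cite{GJ23}. We give a direct argument that works in all $3$--manifolds. It uses Whitehead's graphs~\cite{Whi36}, and it borrows from~\cite{Wil18} the idea of removing their cut vertices and then gluing local solutions together.

\begin{example}
Let $Y=(S^1\times S^2)\#(S^1\times S^2)$, so that $\pi$ is free on generators $a$ and $b$, and let $x=a^2ba^{-1}b^{-1}$. There is an embedded sphere whose algebraic intersection number with $x$ is one. A dual sphere would make $x$ part of a basis of $\pi$. This is impossible, because killing $x$ gives a nonabelian Baumslag--Solitar group. Hence $\AC(Y,x)$ contains a bi-Lipschitz copy of every $\Z^r$, while the homologous class $a$ contains just one concordance class.
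\end{example}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

The implications (\ref{it:one})$\implies$(\ref{it:finite})$\implies$(\ref{it:bounded}) are immediate. In Section~\ref{sec:spheres} we prove (\ref{it:dual})$\implies$(\ref{it:one}) and (\ref{it:cover})$\implies$(\ref{it:dual}).

The rest of the paper proves (\ref{it:bounded})$\implies$(\ref{it:cover}) by contraposition. In Section~\ref{sec:colourings} we turn a relation in a finite cover into a quotient $Q$. In Section~\ref{sec:signature} we show that the total signature is invariant under almost-concordance, and that a crossing change moves it a bounded distance. In Section~\ref{sec:realisation} we make it grow linearly in many independent directions. A link has finitely many homomorphisms to $Q$, which a concordance may permute. Section~\ref{sec:proofs} deals with this last ambiguity and completes the proofs of all three theorems.

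\begin{convention}
Links miss a fixed base point of $Y$. A bar denotes the involution $g\mapsto g^{-1}$ of a group ring, and $\N$ contains $0$. We use two consequences of geometrisation: $\pi\neq1$, and fundamental groups of closed $3$--manifolds are residually finite~\cite{Hem87,AFW15}.
\end{convention}

\section{Sphere systems}\label{sec:spheres}

For completeness we begin with (\ref{it:dual})$\implies$(\ref{it:one}). The proof is Norman's trick~\cite{Nor69}.

\begin{proposition}\label{prop:lightbulb}
If $x$ has dual spheres, then any two links in $x$ are smoothly concordant.
\end{proposition}

\begin{proof}
Let $L$ have dual spheres $S_i$, and let $L'$ be homotopic to $L$. There is a generically immersed union of annuli $F\subset Y\times[0,1]$ from $L$ to $L'$ that is a product over some interval $[0,\varepsilon]$. The spheres $S_i\times\{t\}$, for $0<t<\varepsilon$, are disjoint, and each meets $F$ once.

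At each double point choose one sheet, lying on the $i$-th annulus say. Join the double point within that annulus to the intersection point with a sphere $S_i\times\{t\}$. Use a different $t$ for each double point, and choose the arcs to be disjoint, with interiors missing all double points. Tube the other sheet to the sphere along the arc. This removes the double points, and it changes the annuli by connected sums with spheres. We obtain a smooth concordance from $L$ to $L'$.
\end{proof}

\subsection{Removing cut vertices}

\begin{definition}
Let $\cS\subset Y$ be a finite union of disjoint embedded spheres transverse to $L$. The components $P$ of $Y$ cut along $\cS$ are the \emph{pieces}. Write $\wh P$ for the result of capping off $\partial P$ with balls. We call $\cS$ a \emph{sphere system} if every $\wh P$ is irreducible, where $S^3$ counts as irreducible. The \emph{excess} of $(L,\cS)$ is the number of points of $L\cap\cS$ minus the number of spheres of $\cS$ that meet $L$.
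\end{definition}

Sphere systems exist by the prime decomposition theorem. The excess is a nonnegative integer.

\begin{const}[Whitehead graph]
The intersection $L\cap P$ consists of arcs and circles. Cone the endpoints of the arcs to the centres of the capping balls. We obtain a graph $\Gamma_P\subset\wh P$, whose vertices are the centres and whose edges correspond to the arcs. The circles are retained as components without vertices.

Let $\Gamma$ be $\Gamma_P$ or a cover of it. A vertex $e$ of $\Gamma$ is a \emph{cut vertex} if the half-edges at $e$ do not all lie in the same component of the space $\Gamma\sm\{e\}$.
\end{const}

\begin{lemma}\label{lem:nocut}
Suppose that $(L,\cS)$ has least excess among all pairs consisting of a link in $x$ and a sphere system. Then each $\wh P$ has a finite cover $\wh P'$ in which the preimage $\Gamma'$ of $\Gamma_P$ has no cut vertex.
\end{lemma}

\begin{proof}
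The graph $\Gamma_P$ has finitely many subgraphs. By residual finiteness, there is a finite regular cover $\wh P'\to\wh P$ such that a connected subgraph lifts to $\wh P'$ only if its fundamental group has trivial image in $\pi_1(\wh P)$. Suppose that $\Gamma'$ has a cut vertex, lying over the vertex $e$. Then all vertices over $e$ are cut vertices.

Consider pairs $(e',B')$ where $e'$ lies over $e$ and $B'$ is a component of $\Gamma'\sm\{e'\}$ adjacent to $e'$. Choose one for which $B'$ has the fewest edges. We claim that $B'$ contains no vertex $e''$ over $e$. Otherwise, since $e''$ is a cut vertex, some component $B''$ of $\Gamma'\sm\{e''\}$ adjacent to $e''$ misses $e'$. Then $B''\subset B'$, and $B''$ contains none of the edges at $e'$. This contradicts the choice of $B'$.

It follows that $B'$ is a component of the preimage of a component $B$ of $\Gamma_P\sm\{e\}$. A deck transformation that preserves $B'$ fixes its only frontier point $e'$, and so is trivial. Hence $B'\cup\{e'\}$ maps homeomorphically to $B\cup\{e\}$. We conclude that $\pi_1(B\cup\{e\})$ has trivial image in $\pi_1(\wh P)=\pi_1(P)$, and that $B$ contains some but not all of the half-edges at $e$.

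Let $S_e\subset\partial P$ be the sphere corresponding to $e$. Choose a disc $\Delta\subset S_e$ that contains exactly those points of $L\cap S_e$ whose half-edges lie in $B$. Choose also a maximal tree in $B\cup\{e\}$. Let $R$ be a thin regular neighbourhood in $P$ of the union of $\Delta$, the boundary spheres corresponding to the vertices of $B$, and the arcs of the tree. Then $R$ is a ball with holes, and its frontier in $P$ is a disc $D$ with $\partial D\subset S_e$.

The arcs and circles that do not belong to $B$ miss $R$. Each arc of $B$ outside the tree closes up through $R$ to a null-homotopic loop in $P$, so it can be homotoped into $R$ relative to its endpoints. After these homotopies and a small perturbation, we have a link in $x$ that is disjoint from $D$ and has the same intersection with $\cS$ as before.

Compress the sphere $S\subset\cS$ corresponding to $S_e$ along $D$. On one side of $S$, this cuts $R$ off from $P$. On the other side, it attaches a $2$--handle to a boundary sphere, which merely adds a hole. So the result is again a sphere system. Both of the new spheres meet the link, and the total number of intersection points is unchanged. The excess has decreased, which is a contradiction.
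\end{proof}

\subsection{Constructing a relation}

We use the theorem that the fundamental group of a closed $3$--manifold is \emph{good} in the sense of Serre: the map to its profinite completion induces isomorphisms on cohomology with finite coefficients. See~\cite{Cav12} and~\cite{AFW15}. It rests on the work of Agol~\cite{Ago13} and Wise, and of Wilton and Zalesskii~\cite{WZ10}.

\begin{lemma}\label{lem:good}
Let $M$ be a connected finite cover of a closed, oriented, irreducible $3$--manifold. There is a finite cover of $M$ in which the full preimage of every mod $2$ one-cycle of $M$ is null-homologous mod $2$.
\end{lemma}

\begin{proof}
If $\pi_1(M)$ is finite, take the universal cover. Otherwise $M$ is aspherical. By goodness, each of the finitely many classes in $H^2(M;\F_2)$ is pulled back from a finite quotient of $\pi_1(M)$. So all of them vanish in some finite cover. Taking full preimages of one-cycles is Poincar\'e dual to pulling back on $H^2$.
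\end{proof}

Homotopies lift to covers, so condition (\ref{it:cover}) does not depend on the choice of $L$ in $x$. The next theorem is (\ref{it:cover})$\implies$(\ref{it:dual}).

\begin{theorem}\label{thm:relation}
If $x$ does not have dual spheres, then in some finite cover of $Y$ a nonempty union of components of the preimage of $L$ is null-homologous mod $2$.
\end{theorem}

\begin{proof}
Take $(L,\cS)$ of least excess. For each sphere $S$ of $\cS$, let $U_S$ be the vector space of functions $L\cap S\to\F_2$ whose values sum to zero. For each piece $P$ take $\wh P'$ and $\Gamma'$ as in Lemma~\ref{lem:nocut}, and let $Z_P=H_1(\Gamma';\F_2)$. An element of $Z_P$ assigns weights in $\F_2$ to the edges and circles of $\Gamma'$.

Let $e'$ be a vertex of $\Gamma'$ that corresponds to one side of the sphere $S$. Reading off the weights of the half-edges at $e'$ defines a linear map $Z_P\to U_S$. Since $e'$ is not a cut vertex, any two of these half-edges lie on a cycle that uses no other half-edge at $e'$. So this map is onto.

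Some $Z_P$ is nonzero. Indeed, otherwise every $U_S$ vanishes and no $L\cap P$ contains a circle. Then each sphere meets $L$ at most once and each component of $L$ meets some sphere, so that $\cS$ contains dual spheres.

Apply Lemma~\ref{lem:good} to $\wh P'$ and remove the preimages of the capping balls. This gives a cover $P''\to P$, of degree $n_P$ say. Each $z\in Z_P$ pulls back to a weighting of the arcs and circles over $L\cap P$, and the weighted sum vanishes in $H_1(P'',\partial P'';\F_2)$.

Let $n$ be a common multiple of the numbers $n_P|Z_P|$. For every $P$ and every $z\in Z_P$, take $n/(n_P|Z_P|)$ copies of $P''$ weighted by $z$. Over each side of a sphere $S$ there are now $n$ boundary spheres, each labelled by an element of $U_S$. Because the maps $Z_P\to U_S$ are linear and onto, each label occurs exactly $n/|U_S|$ times on each side. We can therefore glue the boundary spheres over the two sides of $S$ in pairs with equal labels.

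The result is an $n$--fold cover $\wt Y\to Y$, possibly disconnected, in which the weights are constant along each component of the preimage of $L$. They define a nonzero mod $2$ cycle $c$, whose class vanishes in $H_1(\wt Y,\wt\cS;\F_2)$. Here $\wt\cS$ is the preimage of $\cS$. Since $H_1(\wt\cS;\F_2)=0$, the cycle $c$ is null-homologous. Restrict to a component of $\wt Y$ on which $c$ is nonzero.
\end{proof}

\section{Colourings}\label{sec:colourings}

\begin{definition}
A \emph{coefficient system} consists of a finite group $Q$, a normal subgroup $A$ that is an abelian $p$--group for some prime $p$, and a homomorphism $\phi\colon\pi\to G:=Q/A$. A \emph{colouring} of $L$ is a homomorphism $\psi\colon\pi_1(X_L)\to Q$ that lifts the composite $\pi_1(X_L)\to\pi\to G$. It is \emph{full} if it is onto and $\psi(N(L))=A$. The finite set of all colourings is denoted by $\Col(L)$.
\end{definition}

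A colouring sends $N(L)$ into $A$, so it factors through $\pi_1(X_L)/N(L)_2$.

\begin{lemma}\label{lem:transport}
Each of the following gives a bijection $\Col(L)\to\Col(L')$.
\begin{enumerate}[(i)]
\item A concordance from $L$ to $L'$. Corresponding colourings extend to a common homomorphism on the fundamental group of the concordance exterior.
\item A crossing change or a local knot, supported in a ball $B$. Corresponding colourings agree outside $B$.
\item A winding number one satellite operation, supported in a solid torus $V$. Corresponding colourings agree outside $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The annuli have normal bundles~\cite[Section 9.3]{FQ90}. Let $E$ be their exterior. The Mayer--Vietoris sequence shows that
\begin{equation}\label{eq:acyclic}
H_*(E,X_L;\Z\pi)=0=H_*(E,X_{L'};\Z\pi).
\end{equation}
The map $\pi_1(E)\to\pi$ is onto, so we can join the two base points by a path in $E$ that projects to a null-homotopic loop in $Y$. The kernel $N(E)$ of this map has abelianisation $H_1(E;\Z\pi)$, and similarly for $N(L)$. By the five lemma,
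\[\pi_1(X_L)/N(L)_2\to\pi_1(E)/N(E)_2\]
is an isomorphism over $\pi$. The same holds for $L'$.

(ii) Let $\tau=L\cap B$. On $B\sm\tau$ a colouring takes values in the abelian group $A$. So a lift of $\phi$ defined outside $B$ extends to a colouring exactly when its restriction to $\partial B\sm\tau$ factors through the surjection $H_1(\partial B\sm\tau)\to H_1(B\sm\tau)$. The extension is then unique. The kernel of this surjection depends only on how the arcs of $\tau$ pair up their endpoints, and the pairing is the same for $L'$.

(iii) Let $K\subset V$ be the pattern, and let $N_K$ be the kernel of $\pi_1(V\sm K)\to\pi_1(V)$. The preimage of $K$ in the universal cover of $V$ is a single line. Hence the abelianisation of $N_K$ is $\Z$, generated by a meridian, and $\pi_1(V)$ acts trivially on it. Therefore
\[\pi_1(V\sm K)/(N_K)_2=H_1(V\sm K)\cong\pi_1(\partial V).\]
Every colouring factors through this group on $V\sm K$, so colourings of $L$ extend uniquely to colourings of $L'$, and all colourings of $L'$ arise in this way.
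\end{proof}

We will test signatures on the elements of one of the following subsets of $Q$:
\begin{align*}
T&=Q\sm A,\\
T'&=\{g\in Q\mid gA\text{ is not conjugate in $G$ to a power of any }\phi(x_i)\}\subset T.
\end{align*}
Call a class function $f\colon Q\to\R$ \emph{balanced} if $f(g^{-1})=f(g)$ for all $g$, and $f$ sums to zero over every coset of $A$.

\begin{proposition}\label{prop:system}
Suppose that condition~(\ref{it:cover}) fails, and let $n\geq1$. There is a coefficient system for which $L$ has a full colouring, and for which the restrictions to $T$ of the balanced functions form a space of dimension at least $n$. If a finite cover of $Y$ has $b_1\geq2$, the same is true with $T'$ in place of $T$.
\end{proposition}

\begin{proof}
First let $\pi$ be finite. Choose a prime $p>2n$ that does not divide $|\pi|$. Then $Y$ is an $\F_p$--homology sphere, so some homomorphism $\pi_1(X_L)\to\Z/p$ is nontrivial on a meridian. We obtain a full colouring with $Q=\Z/p\times\pi$ and $A=\Z/p$. Let $\zeta$ be a primitive $p$-th root of unity. The functions $(a,h)\mapsto\zeta^{ja}+\zeta^{-ja}$, for $1\leq j\leq n$, are balanced. They are linearly independent on $T$ because $\pi\neq1$.

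Now let $\pi$ be infinite. Take a connected finite cover $\wt Y$ in which the components of the preimage $\wt L$ are dependent mod $2$. A relation pulls back to a relation in any further cover, so we may assume that $\wt Y$ is regular. Let $\wt X$ be the exterior of $\wt L$. In the exact sequence
\[H_2(\wt Y;\F_2)\to\F_2^{\pi_0(\wt L)}\to H_1(\wt X;\F_2),\]
the first map records intersection numbers with the components, so it is not onto. Thus some meridian is nonzero in $H_1(\wt X;\F_2)$. Let $Q_0$ be the quotient of $\pi_1(X_L)$ by the kernel of $\pi_1(\wt X)\to H_1(\wt X;\F_2)$. The image $A$ of $N(L)$ in $Q_0$ is a nontrivial abelian $2$--group, and $G_0=Q_0/A$ is a quotient of $\pi$.

Let $\phi\colon\pi\to G$ be any finite quotient through which $\pi\to G_0$ factors, and let $D=\ker(G\to G_0)$. The image of $\pi_1(X_L)$ in $Q_0\times G$ is the fibre product $Q=Q_0\times_{G_0}G$, and we obtain a full colouring with values in $Q$. The group $Q$ has $A\times D$ as a normal subgroup. Suppose that $\Omega\subset D\sm\{1\}$ is nonempty, and invariant under inversion and under conjugation in $G$. Define $f_\Omega$ to be zero outside $A\times\Omega$, and on $A\times\Omega$ set
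\[f_\Omega(a,h)=\begin{cases}|A|-1& a=1,\\ -1& a\neq1.\end{cases}\]
This is a nonzero balanced function supported in $T$. So it suffices to choose $G$ so that there are $n$ disjoint sets $\Omega$. As $\pi$ is infinite and residually finite, we can arrange that there is a strictly decreasing chain $D=D_0>D_1>\dots>D_n$ of normal subgroups of $G$. Take the sets $D_{j-1}\sm D_j$.

For the last statement, choose a finite index normal subgroup $H$ of $\pi$ that lies in $\ker(\pi\to G_0)$ and has $b=b_1(H)\geq2$. For a prime $\ell$, let $G$ be the quotient of $\pi$ by the kernel of
\[H\to (H_1(H)/\text{torsion})\otimes\F_\ell=\F_\ell^b.\]
Then $\F_\ell^b\subset D$, and the $G$--conjugacy classes in $\F_\ell^b$ have at most $[\pi:H]$ elements. The powers of $\phi(x_i)$ that lie in $\F_\ell^b$ form a cyclic group. So the conjugates of all such powers lie on at most $m[\pi:H]$ lines. For large $\ell$, the complement of these lines contains $n$ disjoint sets $\Omega$ as above, and the corresponding functions $f_\Omega$ are supported in $T'$.
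\end{proof}

\section{The total signature}\label{sec:signature}

Suppose that $Q$ acts on a compact oriented $4$--manifold $W$, preserving the orientation. The quotient of $H_2(W;\R)$ by the radical of the intersection form splits into invariant positive and negative definite subspaces $H^\pm$. Set
\[\sign(g,W)=\operatorname{tr}(g|H^+)-\operatorname{tr}(g|H^-).\]
We need the following case of the equivariant signature theorem for manifolds with boundary~\cite{APS75,Don78}.

\begin{theorem}[Atiyah--Patodi--Singer, Donnelly]\label{thm:eta}
Let a finite group $Q$ act smoothly on a closed oriented $3$--manifold $\Sigma$, preserving the orientation, and let $g\in Q$ have no fixed points. There is a real invariant $\eta_g(\Sigma)$ with the following properties.
\begin{enumerate}[(i)]
\item It is additive under disjoint union, and changes sign with the orientation.
\item It vanishes if $g$ preserves no component of $\Sigma$.
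\item If $\Sigma$ is the boundary of a compact, oriented, smooth $Q$--manifold $W$ on which $g$ has no fixed points, then $\eta_g(\Sigma)=\sign(g,W)$.
\end{enumerate}
\end{theorem}

Up to sign, $\eta_g$ is the equivariant eta invariant of the signature operator for an invariant metric. It is built from the traces of $g$ on eigenspaces, which gives (i) and (ii). The local terms in Donnelly's formula are integrals over the fixed set of $g$, which gives (iii). The same formula on a cylinder shows independence of the metric. Powers of $g$ are allowed to have fixed points.

Fix a coefficient system. A colouring $\psi$ determines a $Q$--cover of $X_L$, possibly disconnected, which extends to a cover $\Sigma(L,\psi)\to Y$ branched over $L$. The quotient $\Sigma(L,\psi)/A$ is the unbranched $G$--cover of $Y$ given by $\phi$. Hence the elements of $T$ have no fixed points in $\Sigma(L,\psi)$.

\begin{definition}
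The \emph{total signature} of $(L,\psi)$ is
\[\sigma(L,\psi)=\big(\eta_g(\Sigma(L,\psi))\big)_{g\in T}\in\R^T.\]
Its restriction to $T'$ is denoted by $\sigma'(L,\psi)$. We give $\R^T$ and $\R^{T'}$ the maximum norm.
\end{definition}

\subsection{Concordance}

\begin{lemma}\label{lem:concordance}
If $\psi$ and $\psi'$ correspond under a concordance from $L$ to $L'$, then $\sigma(L,\psi)=\sigma(L',\psi')$.
\end{lemma}

\begin{proof}
Let $E$ be the exterior of the concordance. By~\eqref{eq:acyclic}, the pair $(E,X_L)$ is acyclic with coefficients in any $\Z\pi$--module. Since $A$ is a normal $p$--subgroup, the kernel of $\F_pQ\to\F_pG$ is a nilpotent ideal. Its powers give a finite filtration of $\F_pQ$ whose quotients are $G$--modules. Hence $H_*(E,X_L;\F_pQ)=0$. By finite generation and the universal coefficient theorem, $H_*(E,X_L;\R Q)=0$.

Let $W$ be the $Q$--cover of $Y\times[0,1]$ branched over the concordance. It is obtained from the cover of $E$ by attaching products of solid tori with $[0,1]$. Thus $H_*(W,\Sigma(L,\psi);\R)=0$, and the intersection form of $W$ vanishes. Elements of $T$ have no fixed points in $W$. If the concordance is smooth, Theorem~\ref{thm:eta} finishes the proof.

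In general we use stable smoothing: a compact connected $4$--manifold with trivial Kirby--Siebenmann invariant becomes smoothable, relative to its boundary, after connected sum with copies of $S^2\times S^2$~\cite[Section 8.6]{FQ90}. We can first kill the Kirby--Siebenmann invariant of $E$ by adding the $E_8$--manifold if necessary. So $E\#Z$ is smoothable for some closed simply connected $Z$. The corresponding branched cover is smooth, and it is the connected sum of $W$ with $|Q|$ freely permuted copies of $Z$. Its spaces $H^\pm$ are free $\R Q$--modules, so its $g$--signature is zero for $g\neq1$. Apply Theorem~\ref{thm:eta} to this manifold.
\end{proof}

\subsection{Local knots, crossing changes and satellites}

\begin{lemma}\label{lem:local}
Let $(L,\psi)$ and $(L',\psi')$ correspond as in Lemma~\ref{lem:transport}.
\begin{enumerate}[(i)]
\item For a local knot, $\sigma(L,\psi)=\sigma(L',\psi')$.
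\item For a crossing change, $\|\sigma(L,\psi)-\sigma(L',\psi')\|\leq3|Q|$.
\item For a winding number one satellite operation, $\sigma'(L,\psi)=\sigma'(L',\psi')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\subset Y$ be the ball or solid torus that supports the move. Let $g\in T$ in the first two cases, and $g\in T'$ in the third. Write
\[\Sigma(L,\psi)=M_0\cup_\Phi M_1,\qquad \Sigma(L',\psi')=M_0\cup_\Phi M_2,\]
where $M_1$ and $M_2$ lie over $Z$, and $\Phi$ lies over $\partial Z$. As in Wall's study of non-additivity~\cite{Wal69}, take the product of $\Phi$ with a hexagon, and attach the three manifolds $M_i\times[0,1]$ along alternate sides. We obtain a smooth $Q$--manifold $W$ on which $g$ has no fixed points. Its boundary consists of $-\Sigma(L,\psi)$, $\Sigma(L',\psi')$ and $M_1\cup_\Phi-M_2$.

The last of these maps equivariantly to the preimage of $Z$ in the $G$--cover of $Y$. The stabilisers of the components of that preimage are the conjugates of $\phi(\pi_1(Z))$, and none of them contains $gA$. So $g$ preserves no component of $M_1\cup_\Phi-M_2$. Theorem~\ref{thm:eta} gives
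\[\eta_g(\Sigma(L',\psi'))-\eta_g(\Sigma(L,\psi))=\sign(g,W).\]

Let $\Lambda_i$ be the kernel of $H_1(\Phi;\R)\to H_1(M_i;\R)$. It has dimension $b_1(\Phi)/2$. The manifold $W$ is homotopy equivalent to the union of the three $M_i$ along $\Phi$. Hence the quotient of $H_2(W;\R)$ by the images of the $H_2(M_i;\R)$ is
\[\{(a_0,a_1,a_2)\in\Lambda_0\oplus\Lambda_1\oplus\Lambda_2\mid a_0+a_1+a_2=0\}.\]
Triples with a zero entry come from $\partial W$, and so lie in the radical. We draw two conclusions. First, the intersection form has rank at most $b_1(\Phi)$, so that $|\sign(g,W)|\leq b_1(\Phi)$. Second, if $\Lambda_1=\Lambda_2$ then the form vanishes, because
\[(a_0,a_1,a_2)=(a_0,-a_0,0)+(0,-a_2,a_2).\]

For a local knot, $\Phi$ is a cover of $S^2$ branched over two points, so it is a union of spheres. This proves (i). For a crossing change there are four branch points. Their complement is homotopy equivalent to a wedge of three circles, so $b_1(\Phi)\leq3|Q|$. This proves (ii).

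For a satellite operation, the proof of Lemma~\ref{lem:transport} shows that the colourings have the same image on $\partial Z$ as on the complement of the link in $Z$. So each component of $M_1$ or $M_2$ has a single boundary torus. In that torus, the preimage of the meridian of $Z$ is homologically nontrivial, and it bounds the preimage of a meridian disc. These classes therefore span both $\Lambda_1$ and $\Lambda_2$. This proves (iii).
\end{proof}

Composing the bijections along a sequence of moves gives the following.

\begin{proposition}\label{prop:lipschitz}
For any two links $L$ and $L'$ in $x$, there is a bijection $\psi\mapsto\psi'$ from $\Col(L)$ to $\Col(L')$ such that
\[\|\sigma(L,\psi)-\sigma(L',\psi')\|\leq3|Q|\,d(L,L')\quad\text{for all }\psi.\]
The same statement holds with $\sigma'$ and $d'$ in place of $\sigma$ and $d$. \qed
\end{proposition}

\section{Realisation}\label{sec:realisation}

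Fix a link $L$ in $x$, and let $I$ be the kernel of $\Z[\pi_1(X_L)]\to\Z\pi$. The meridians normally generate $N(L)$. So each $z\in I$ can be written as a finite sum
\[z=\sum_{j}\varepsilon_j\,a_j(\mu_j-1)b_j,\]
where $\varepsilon_j=\pm1$, the $\mu_j$ are meridians, and $a_j,b_j\in\pi_1(X_L)$.

\begin{const}[The curve $U(z)$]\label{const:curve}
Begin with a small unknot $U_0\subset X_L$. For each $j$, choose a small ball $B_j$ centred on the component with meridian $\mu_j$. Push two thin fingers of $U_0$ along arcs in $X_L$ into $B_j$. Arrange that the two fingertips and the strand of $L$ form strands $1$, $2$ and $3$ of a trivial braid. At this stage $U_0$ still bounds an embedded disc in $X_L$.

Let $m_1$ and $m_3$ be loops around strands $1$ and $3$. Keep those strands fixed, and reroute strand $2$ along the commutator $m_1^{\pm1}m_3m_1^{\mp1}m_3^{-1}$. This is the Borromean braid. After doing so for every $j$, call the resulting curve $U(z)$.

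Passing strand $2$ through strand $1$ twice removes the letters $m_1^{\pm1}$, and restores the trivial braid without touching $L$. The two double points of this homotopy have opposite signs. They are separated along strand $2$ by the letter $m_3$, so their group elements have the form $ab$ and $a\mu_jb$. The elements $a$ and $b$ can be prescribed by the routes of the two fingers, and the signs by the exponent of $m_1$. We choose these so that the two double points contribute $\varepsilon_ja_j(\mu_j-1)b_j$.

The \emph{support} of $U(z)$ is the union of a ball around the original $U_0$, the balls $B_j$, and thin tubes around the fingers.
\end{const}

The curve $U(z)$ has two properties. First, it is null-homotopic in the complement of $L$, within its support, by a homotopy whose double points sum to $z$. Second, the Borromean braid becomes trivial when strand $3$ is deleted. So $U(z)$ bounds an embedded disc within its support, and this disc can be chosen to meet $L$ in a fixed number of points in each $B_j$ and nowhere else.

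\begin{const}[The links $L_v$]\label{const:family}
Let $z_1,\dots,z_n\in I$. For each $i$ choose copies $U_{i,1},U_{i,2},\dots$ of $U(z_i)$, all made using the same expression for $z_i$. Supports are thin neighbourhoods of graphs, so by general position we can choose them, one after another, to be disjoint from each other and from the base point.

For $v\in\N^n$, perform $+1$ surgery on the curves $U_{i,k}$ with $k\leq v_i$. These curves bound disjoint discs in $Y$. So the surgered manifold is identified with $Y$ by a diffeomorphism that is the identity away from the discs. Under this identification $L$ becomes a link $L_v$, obtained by inserting a full twist at each disc.
\end{const}

A full twist on $s$ strands is a product of $\binom{s}{2}$ crossing changes. Hence $L_v$ lies in the class $x$, and there is a constant $C_1$ such that
\begin{equation}\label{eq:upper}
d'(L_v,L_w)\leq d(L_v,L_w)\leq C_1|v-w|.
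\end{equation}

Let $W_v$ be obtained from $X_L\times[0,1]$ by attaching $2$--handles along the surgery curves. It is a bordism rel.\ boundary from $X_L$ to $X_{L_v}$. The attaching circles are null-homotopic, so $W_v$ is homotopy equivalent to the wedge of $X_L$ with spheres $S_{i,k}$. Each of these is the union of the core of a handle with the null-homotopy of Construction~\ref{const:curve}.

The spheres are pairwise disjoint. The self-intersection of $S_{i,k}$ over $\Z[\pi_1(X_L)]$ is $z_i+\ol{z_i}$ plus an integer. Since $z_i$ has augmentation zero, this integer is the ordinary self-intersection number, which is the framing $+1$. Thus the equivariant intersection form on the spheres is diagonal, with entries
\begin{equation}\label{eq:form}
\lambda_i=1+z_i+\ol{z_i}.
\end{equation}

\begin{lemma}\label{lem:map}
There is a map $f_v\colon X_{L_v}\to X_L$ over $\pi$ that is a meridian preserving homeomorphism on the boundary and is onto on fundamental groups. It induces isomorphisms on $\Z\pi$--homology and on the quotients of the fundamental groups by $N(\,\cdot\,)_q$, for all $q$.
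\end{lemma}

\begin{proof}
Use the null-homotopies to extend the projection $X_L\times[0,1]\to X_L$ to a retraction $W_v\to X_L$ that kills the spheres $S_{i,k}$. Let $f_v$ be its restriction to $X_{L_v}$. It has the stated behaviour on the boundary. It is onto on fundamental groups, because $W_v$ is also built from $X_{L_v}$ by attaching $2$--handles. It is a map over $\pi$, because the identification in Construction~\ref{const:family} is the identity outside a union of disjoint balls.

The homology $H_*(W_v,X_{L_v};\Z\pi)$ is free on the cocores of the handles. Each $\lambda_i$ maps to $1\in\Z\pi$, so the spheres map to a basis of it. Hence $H_*(W_v;\Z\pi)$ is the direct sum of $H_*(X_{L_v};\Z\pi)$ and the span of the spheres. The latter is the kernel of the retraction, so $f_v$ is a $\Z\pi$--homology equivalence.

It follows that $N(L_v)\to N(L)$ is an isomorphism on $H_1$ and is onto on $H_2$. By Stallings' theorem~\cite{Sta65} it induces isomorphisms on all lower central series quotients. The five lemma completes the proof.
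\end{proof}

Now fix a coefficient system. The case $q=2$ of the lemma shows that $\psi\mapsto\psi_v:=\psi\circ(f_v)_*$ is a bijection $\Col(L)\to\Col(L_v)$.

An element $\lambda=\ol\lambda$ of $\R Q$ defines an invariant symmetric form on $\R Q$, whose value on $(a,b)$ is the coefficient of $1$ in $a\lambda\ol b$. Let $s(\lambda)\in\R^T$ be the collection of its $g$--signatures.

\begin{lemma}\label{lem:linear}
For every $\psi\in\Col(L)$ we have
\[\sigma(L_v,\psi_v)=\sigma(L,\psi)+\Theta_\psi(v),\qquad\text{where}\quad\Theta_\psi(v)=\sum_{i=1}^n v_i\,s(\psi(\lambda_i)).\]
\end{lemma}

\begin{proof}
Attach $2$--handles to $\Sigma(L,\psi)\times[0,1]$ along all lifts of the surgery curves. This gives a smooth $Q$--bordism to $\Sigma(L_v,\psi_v)$, on which the elements of $T$ have no fixed points. Its second homology with real coefficients is the sum of $H_2(\Sigma(L,\psi);\R)$, which lies in the radical, and one copy of $\R Q$ for each sphere $S_{i,k}$. By~\eqref{eq:form} these copies are orthogonal and carry the forms $\psi(\lambda_i)$. Apply Theorem~\ref{thm:eta}.
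\end{proof}

\begin{proposition}\label{prop:injective}
Take a coefficient system and a full colouring $\psi$ as in Proposition~\ref{prop:system}. Then $z_1,\dots,z_n\in I$ can be chosen so that the linear map $\Theta_\psi\colon\R^n\to\R^T$ is injective. If the system was chosen for $T'$, they can be chosen so that the composite $\R^n\to\R^{T'}$ is injective.
\end{proposition}

\begin{proof}
Write $\R Q=\bigoplus_\alpha R_\alpha$ as a sum of simple algebras, indexed by the irreducible real representations of $Q$. Each $R_\alpha$ is preserved by the involution. Let $e_\alpha$ be its unit, and let $\chi_\alpha$ be its character as a left $Q$--module. The $\chi_\alpha$ form an orthogonal basis of the real class functions that are invariant under inversion.

Call $\alpha$ \emph{active} if $A$ acts nontrivially on it. The inactive characters span the functions that are pulled back from $G$, and the balanced functions are the orthogonal complement of these. So the active characters span the balanced functions. By Proposition~\ref{prop:system}, there are active $\alpha_1,\dots,\alpha_n$ whose characters are linearly independent on $T$, respectively on $T'$.

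Let $J=\ker(\Z Q\to\Z G)$. Then $J\otimes\R$ is the sum of the active $R_\alpha$; let $e$ be its unit. Choose $y_i\in J\otimes\mathbb{Q}$ close to $e-2e_{\alpha_i}$, and choose a large positive integer $c$ with $cy_i\in J$. The form defined by $1+c(y_i+\ol{y_i})$ is then negative definite on $R_{\alpha_i}$, and positive definite on every other $R_\alpha$. Since $\psi$ is full, $\psi(I)=J$, so we can lift $cy_i$ to an element $z_i\in I$.

The character of the regular representation vanishes on $T$. Hence $s(\psi(\lambda_i))$ is the restriction of $-2\chi_{\alpha_i}$ to $T$, and the proposition follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Proposition~\ref{prop:lipschitz} does not say which bijection of colourings occurs, so we cannot simply follow the colourings $\psi_v$. We get around this by sorting the total signatures, and by restricting $v$ to a cone on which the position of $\psi_v$ in the sorted list is under control.

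\begin{proposition}\label{prop:final}
If condition~(\ref{it:cover}) fails, then the conclusion of Theorem~\ref{thm:flats} holds. If in addition a finite cover of $Y$ has $b_1\geq2$, then the conclusion of Theorem~\ref{thm:satellites} holds.
\end{proposition}

\begin{proof}
We prove the first statement. For the second, replace $T$, $\sigma$ and $d$ by $T'$, $\sigma'$ and $d'$ throughout.

Apply Propositions~\ref{prop:system} and~\ref{prop:injective} with $n=2r$. We obtain links $L_v$ and a colouring $\psi$ of $L$ for which $\Theta_\psi$ is injective. Let $\Xi$ be the set of $\xi\in\Col(L)$ with $\Theta_\xi\neq\Theta_\psi$. Since $\Xi$ is finite, there is a vector $u\in\R^n$ with positive entries such that $\Theta_\xi(u)\neq\Theta_\psi(u)$ for all $\xi\in\Xi$. Choose a basis $\{\ell_j\}$ of the dual of $\R^T$ such that no $\ell_j$ vanishes on any of the vectors $\Theta_\xi(u)-\Theta_\psi(u)$ with $\xi\in\Xi$.

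There is then an open convex cone $\mathcal{K}$ in the positive orthant, containing $u$, on which each function $\ell_j\circ(\Theta_\xi-\Theta_\psi)$ with $\xi\in\Xi$ has constant nonzero sign. Let $n_j$ be the number of $\xi\in\Xi$ for which this sign is negative. For $v\in\mathcal{K}\cup\{0\}$, list the numbers $\ell_j(\Theta_\xi(v))$, for all $\xi\in\Col(L)$, in increasing order with multiplicity. The entry in position $n_j+1$ is $\ell_j(\Theta_\psi(v))$.

For any link $L'$ in $x$, define $h_j(L')$ to be the entry in position $n_j+1$ of the increasing list of the numbers $\ell_j(\sigma(L',\xi))$, for $\xi\in\Col(L')$. If each number in a finite list moves by at most $\delta$, then so does each entry of the sorted list. Proposition~\ref{prop:lipschitz} therefore shows that $h_j$ is Lipschitz with respect to $d$. For the same reason, Lemma~\ref{lem:linear} shows that
\[\big|h_j(L_v)-\ell_j(\Theta_\psi(v))\big|\leq\max_{\xi\in\Col(L)}|\ell_j(\sigma(L,\xi))|\]
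for all integer vectors $v\in\mathcal{K}\cup\{0\}$. The $\ell_j$ form a basis and $\Theta_\psi$ is injective. So there are constants $c_2,C_2>0$ such that
\begin{equation}\label{eq:lower}
d(L_v,L_w)\geq c_2|v-w|-C_2
\end{equation}
for all integer vectors $v,w\in\mathcal{K}\cup\{0\}$.

Choose $2r$ linearly independent integer vectors $u_1^\pm,\dots,u_r^\pm$ in $\mathcal{K}$. For $k\in\Z^r$ let
\[v(k)=\sum_{i=1}^r\big(\max(k_i,0)\,u_i^++\max(-k_i,0)\,u_i^-\big)\in\mathcal{K}\cup\{0\}.\]
The map $k\mapsto v(k)$ is bi-Lipschitz. Choose a positive integer $M$ so large that $c_2M|v(k)-v(k')|\geq2C_2$ whenever $k\neq k'$, and set $L(k)=L_{Mv(k)}$. Then $L(0)=L$, and the inequalities of Theorem~\ref{thm:flats} follow from~\eqref{eq:upper} and~\eqref{eq:lower}. Lemma~\ref{lem:map} provides the maps of exteriors.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:flats} and~\ref{thm:satellites}]
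If $x$ does not have dual spheres, then (\ref{it:cover}) fails by Theorem~\ref{thm:relation}. So Theorems~\ref{thm:flats} and~\ref{thm:satellites} follow from Proposition~\ref{prop:final}.

In Theorem~\ref{thm:main}, the implication (\ref{it:dual})$\implies$(\ref{it:one}) is Proposition~\ref{prop:lightbulb}, and (\ref{it:one})$\implies$(\ref{it:finite})$\implies$(\ref{it:bounded}) is clear. Proposition~\ref{prop:final} with $r=1$ gives (\ref{it:bounded})$\implies$(\ref{it:cover}). Finally (\ref{it:cover})$\implies$(\ref{it:dual}) is Theorem~\ref{thm:relation}.
\end{proof}

\end{document}
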